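\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Fz}{\mathbb{F}}
\newcommand{\Qz}{\mathbb{Q}}
\newcommand{\Sz}{\mathbb{S}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\bK}{\mathbf K}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\Hc}{H_{\mathrm{cont}}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
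\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Diffeomorphism groups over local fields]{A Madsen--Weiss theorem for diffeomorphism groups over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the continuous cohomology of the diffeomorphism group of an arbitrary compact analytic manifold of positive dimension $n$ over a non-archimedean local field $F$. In all degrees and for all constant discrete coefficients, it is the cohomology of the infinite loop space of a Thom spectrum over $B\GL_n(F)$. The main step is a linearization theorem which reduces the K-theory of analytic manifolds to that of affine actions of the kind underlying ring C*-algebras. Away from the residue characteristic $p$, the answer depends only on $n$ and on the residue field. In particular, it is the same for $\Qz_p$ and for $\Fz_p((T))$.
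\end{abstract}

\maketitle

\section{Introduction}

In \cite{CuLi2}, Cuntz and Li computed the K-theory of the ring C*-algebra of $\Fz_q[T]$. Their duality theorem from \cite{CuLi1} turns this into a problem about affine maps of the local field $\Fz_q((T))$. The answer resembles the one for number fields, although the homotopies used there have no counterpart on a totally disconnected space. More general fields were treated in \cite{Li1} and \cite{LiLu}. Later, building on work of Szymik and Wahl \cite{SzWa}, Li attached a K-theory spectrum to every ample groupoid and showed that it governs the homology of the topological full group \cite{Li2}. Bruce, Kubota and Takeishi applied this to the affine groupoids of number fields and found the first non-vanishing homology of their full groups \cite{BKT}.

Here we go from affine maps to all analytic maps, in every dimension. Let $F$ be a non-archimedean local field with residue field $\Fz_q$ of characteristic $p$, and let $M$ be a non-empty compact $F$-analytic manifold of dimension $n \geq 1$. Serre classified such manifolds by an invariant in $\Zz/(q-1)$ \cite{Ser1}. We want to find the characteristic classes of their symmetries, that is, the continuous cohomology of the group $\Diff(M)$ of analytic diffeomorphisms. For real surfaces, the corresponding problem was solved in a stable range by Madsen and Weiss \cite{MaWe}. Diffeomorphism groups over local fields have been studied, for instance, in \cite{Lud} and \cite{Lu}, but we know of no earlier computation of their higher cohomology, even for $M = \Zz_p$.

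Over the reals, a germ of a diffeomorphism is joined to its derivative by a path, and a vector space compactifies to a sphere. We need substitutes for both facts. The first substitute is the shift on digit expansions, which is also the source of the Cuntz algebra $\cO_q$ in \cite{CuLi2}. It acts as the identity on K-theory, and at the same time it pushes every analytic map towards the affine ones. The second substitute is the K-theory of $F^n$ modulo translations. It behaves like a sphere, whose dimension depends on the prime at which one looks at it.

Our final result (Theorem \ref{main}) is an isomorphism
\[
  \Hc^*(\Diff(M);A) \cong H^*(\Omega^\infty_0 \MT_n(F);A)
\]
for every discrete abelian group $A$. It holds in all degrees, without stabilization, and in any characteristic. The spectrum $\MT_n(F)$ is a Thom spectrum over $B\GL_n(F)$. Its homotopy groups are finite, and $\pi_0$ is Serre's group $\Zz/(q-1)$. Away from $p$ it is built from finite groups and depends only on $n$ and $q$. We deduce that for a prime $\ell \neq p$, the group $\Diff(M)$ has non-trivial cohomology modulo $\ell$ if and only if $\ell$ divides $q^n-1$. If moreover $\ell$ does not divide $q-1$, the first class lies in degree exactly $2n-1$. At the prime $p$ there is no cohomology if $F$ has characteristic $p$. In characteristic zero there is none below degree $n[F:\Qz_p]$, and in that degree we find the $p$-power roots of unity of $F$. These results concern $\Diff(M)$ as a topological group. We make no claim about the cohomology of the underlying abstract group.

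The paper is arranged in the following way. Section \ref{review} collects the results we quote, and Sections \ref{not} and \ref{sheaves} provide a language for keeping track of continuity. We then replace $\Diff(M)$ by the K-theory of all compact $n$-manifolds (Section \ref{completion}) and prove the linearization theorem (Section \ref{lin}). The K-theory of affine manifolds is identified with a Thom spectrum in Section \ref{thom}. The main theorem and its consequences follow in Section \ref{final}.

\section{Review}
\label{review}

Manifolds are Hausdorff, $F$-analytic in the sense of \cite{Ser1}, and everywhere of dimension $n \geq 1$. Diffeomorphisms are analytic. We write $\cO$ for the valuation ring of $F$.

\begin{theorem}[\cite{Ser1}]
\label{serre}
Every compact manifold is a finite disjoint union of copies of $\cO^n$. Two non-empty such unions are diffeomorphic if and only if the numbers of copies are congruent modulo $q-1$.
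\end{theorem}

For a symmetric monoidal groupoid $\cC$, let $\bK\cC$ be the connective spectrum obtained by group completion of the $E_\infty$-space $B\cC$. Group completion is a left adjoint, and it commutes with finite products, filtered colimits and geometric realizations. For any groupoid $\cB$, let $\Sym \cB$ be the symmetric monoidal groupoid of finite families of objects of $\cB$.

\begin{theorem}[\cite{Seg1}, \cite{McSe}]
\label{gc}
There are natural identifications $\bK \Sym \cB \simeq \Sigma^\infty_+ B\cB$ and $H_*(\Omega^\infty \bK\cC) \cong H_*(B\cC)[\pi_0(\cC)^{-1}]$.
\end{theorem}

A spectrum is called connected if its homotopy vanishes in degrees $\leq 0$. We need the Goodwillie tower of $\Sigma^\infty \Omega^\infty$.

\begin{theorem}[see \cite{AhKu}]
\label{tower}
For connected spectra $E$ there is a natural tower $\dots \to P_2E \to P_1E \to P_0E = 0$ under $\Sigma^\infty \Omega^\infty E$. The fibre of $P_rE \to P_{r-1}E$ is $(E^{\wedge r})_{h\Sigma_r}$, and $\Sigma^\infty \Omega^\infty E \to P_rE$ is $r$-connected.
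\end{theorem}

We also use Lazard's theorem that $\Hc^i(G;\Fz_p)$ is finite for every compact $p$-adic Lie group $G$ and every $i$ \cite{Laz}. The next two results enter only in the applications.

\begin{theorem}[\cite{Qui}, Theorem 3]
\label{quillen}
Let $\ell \neq p$ be an odd prime and $e$ the order of $q$ modulo $\ell$. With the product given by block sum,
\[
  \bigoplus_{m \geq 0} H_*(\GL_m(\Fz_q);\Fz_\ell) \cong \Fz_\ell[\varepsilon, \xi_1, \xi_2, \dotsc] \otimes \Lambda[\eta_1, \eta_2, \dotsc],
\]
where $\varepsilon \in H_0(\GL_1)$, $\xi_j \in H_{2je}(\GL_e)$ and $\eta_j \in H_{2je-1}(\GL_e)$.
\end{theorem}

\begin{theorem}[\cite{Li2}, Theorem B]
\label{li}
Consider a purely infinite minimal ample groupoid whose unit space is a Cantor set. Let $\cC$ be the symmetric monoidal groupoid of finite disjoint unions of compact open sets of units, with bisections as morphisms. Then the topological full group has the homology of $\Omega^\infty_0 \bK\cC$.
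\end{theorem}

Several of our tools have predecessors. Proposition \ref{stab} and Lemma \ref{res} are versions with parameters of Theorems B and A of \cite{Li2}. We include short proofs; the one of Proposition \ref{stab} uses an action on germs in the manner of \cite{Seg2}. Spheres attached to $p$-adic vector spaces and Lie groups were constructed in \cite{Cla1}, \cite{BGHS} and \cite{Cla2}, and our object $J$ below is a colimit of transfers as in \cite{BGHS}. That a cut-and-paste K-theory can be a Thom spectrum was shown for real polytopes in \cite{Mal}. The complex of lattices in Section \ref{thom} is the extended Bruhat--Tits building in the form given in \cite{Gra}.

\section{Notations}
\label{not}

Let $\pi$ be a uniformizer of $F$, with $|\pi| = q^{-1}$. Put $V = F^n$, with the maximum norm, $D = \cO^n$ and $\Aff = V \rtimes \GL_n(F)$. An affine manifold is a manifold with a maximal atlas whose transition maps are locally given by elements of $\Aff$. The letter $A$ always stands for a discrete abelian group, and $C(Y,A)$ for the group of locally constant functions $Y \to A$.

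\subsection{Families}

Let $\cP$ be the category of compact metrizable totally disconnected spaces. Let $S \in \cP$, and let $Z$, $Z'$ be manifolds. An \emph{$S$-family} of maps $f_s \colon Z \to Z'$ is a continuous map $S \times Z \to Z'$ which, near each point of $S \times Z$ and in charts, has the form
\[
  f_s(x) = \sum_\alpha a_\alpha(s) (x-x_0)^\alpha, \qquad a_\alpha \text{ continuous}, \quad \sup_s |a_\alpha(s)| \leq C^{|\alpha|+1}
\]
for some constant $C$. These are convergent power series over a Banach algebra of continuous $F$-valued functions. So families can be composed, and the inverse function theorem holds for them.

Let $M$ be a compact manifold, realized as a compact open subset of $D$. For large $m$, it is a union of cosets $b + \pi^m D$. Consider the maps $f \colon M \to D$ which on each of these cosets have an expansion $f(b+\pi^m y) = \sum a_\alpha y^\alpha$ with $|a_\alpha| \leq q^{-|\alpha|}$. They form a compact set for the topology of uniform convergence, and the coefficients are continuous on it. Let $G_m \in \cP$ be the space of those $f \in \Diff(M)$ for which $f$ and $f^{-1}$ belong to this set. As usual for analytic maps, $\Diff(M) = \bigcup G_m$ is given the inductive limit topology. The continuous maps $S \to \Diff(M)$ are then precisely the $S$-families of diffeomorphisms, and $\Diff(M)^k = \varinjlim G_m^k$. By $\Hc^*$ we mean group cohomology defined by continuous cochains.

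\subsection{Sheaves}

A \emph{sheaf} of spaces, spectra or abelian groups is a contravariant functor on $\cP$ which sends finite disjoint unions to products. Limits and colimits of spaces and spectra are homotopy limits and colimits. Operations on sheaves are performed on sections and then sheafified. The stalk of $X$ at $s \in S$ is $X_s = \varinjlim X(S')$, where $S'$ runs through the clopen neighbourhoods of $s$. Sheafification does not change stalks. By compactness, a sheaf of spectra or of abelian groups vanishes if all its stalks do.

We write $\ul{E}$ for the constant sheaf with value $E$. The functor $E \mapsto \ul{E}$ is left adjoint to evaluation at a point. It is fully faithful and commutes with $\Omega^\infty$, and for a spectrum $E$ we have $\pi_i(\ul{E}(S)) = C(S,\pi_i E)$. We define
\[
  H^i(X;A) = [X, \Sigma^i \ul{HA}]
\]
for a sheaf of spectra $X$, and we apply this to sheaves of spaces through $\Sigma^\infty_+$. For constant sheaves it is ordinary cohomology. A map is a \emph{cohomology equivalence} if it induces isomorphisms on $H^*(-;A)$ for all $A$.

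A topological space $Y$ defines the sheaf of sets of continuous maps into $Y$. If $Y \in \cP$, then $H^*(Y;A) = C(Y,A)$, concentrated in degree $0$. The same holds for inductive limits of increasing sequences in $\cP$. This follows from the Milnor sequence, because locally constant functions extend from closed subsets. The bar construction now shows that
\begin{equation}
\label{cont}
  H^*(BG;A) = \Hc^*(G;A)
\end{equation}
if $G$ is $\Diff(M)$ or a second countable locally profinite group. The same is true for coefficients with a continuous $G$-action.

Finally, let $\cM(S)$ be the groupoid of compact manifolds and $S$-families of diffeomorphisms. Let $\cA(S)$ be the groupoid of compact affine manifolds and $S$-families of locally affine diffeomorphisms. Both are symmetric monoidal under disjoint union. Group completion and sheafification give a map of sheaves of spectra
\[
  \bK\cA \longrightarrow \bK\cM.
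\]
By Theorem \ref{serre}, $\pi_0 \bK\cM$ is the constant sheaf with value $\Zz/(q-1)$.

\section{From sheaves to spectra}
\label{sheaves}

The two lemmas of this section will allow us to return to ordinary spaces at the end.

\begin{lemma}
\label{loop}
If $X \to X'$ is a cohomology equivalence between sheaves of connected spectra, then so is $\Omega^\infty X \to \Omega^\infty X'$.
\end{lemma}

\begin{proof}
Let $Q$ be the cofibre, so that $H^*(Q;A) = 0$ for all $A$. For $S, S' \in \cP$ we have $C(S' \times S,A) = C(S',C(S,A))$. Hence
\begin{equation}
\label{internal}
  H^*(Y \wedge S_+;A) = H^*(Y;C(S,A))
\end{equation}
for every sheaf of spectra $Y$. So $Q \wedge S_+$ has no cohomology. The sheaves $\Sigma^\infty_+ S$ generate all sheaves of spectra under shifts and colimits. Therefore $Q \wedge Y$ has no cohomology for any $Y$.

Changing one factor at a time, we see that $X^{\wedge r} \to (X')^{\wedge r}$ is a cohomology equivalence. This property passes to homotopy orbits, and by induction to $P_rX \to P_rX'$. Now use the connectivity statement in Theorem \ref{tower}.
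\end{proof}

Let us call a sheaf of spectra $X$ \emph{small} if, for every $i$, the functor $H^i(X;-)$ commutes with direct sums and the group $H^i(X;\Zz)$ is finite.

\begin{lemma}
\label{const}
Let $X$ be small and connective. Then there is a cohomology equivalence $X \to \ul{E}$, where $E$ is a connective spectrum with finite homotopy groups. Every map from $X$ to a constant sheaf of connective spectra factors uniquely through $\ul{E}$. In particular, $E$ is unique up to equivalence.
\end{lemma}

\begin{proof}
We construct small sheaves $\dots \to X_1 \to X_0 = X$ with $H^i(X_m;-) = 0$ for $i < m$. Suppose that $X_m$ is given. A free resolution of $A$ yields exact sequences
\[
  0 \to H^i(X_m;\Zz) \otimes A \to H^i(X_m;A) \to \Tor(H^{i+1}(X_m;\Zz),A) \to 0.
\]
For $i = m-1$ they show that the finite group $H^m(X_m;\Zz)$ is torsion-free, hence zero. For $i = m$ they then give $H^m(X_m;A) = \Hom(\Pi_m,A)$, where $\Pi_m$ is the dual of the finite group $H^{m+1}(X_m;\Zz)$.

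Let $X_{m+1}$ be the fibre of the universal class $X_m \to \Sigma^m \ul{H\Pi_m}$. It is small, since $H\Pi_m$ has finite homology groups. The universal class induces an isomorphism on $H^m$. On $H^{m+1}$ it induces a map $\Ext(\Pi_m,A) \to H^{m+1}(X_m;A)$. This map is injective: if we embed $A$ in a divisible group $I$, its source is the cokernel of $H^m(X_m;I) \to H^m(X_m;I/A)$. Hence $H^i(X_{m+1};-) = 0$ for $i \leq m$.

Constant sheaves are closed under extensions, because $E \mapsto \ul{E}$ is exact and fully faithful. So the cofibre of $X_{m+1} \to X$ is a constant sheaf $\ul{E_m}$, and the fibre of $E_m \to E_{m-1}$ is $\Sigma^m H\Pi_m$. Put $E = \varprojlim E_m$. The homotopy groups stabilize in each degree, so $\ul{E} = \varprojlim \ul{E_m}$, and $X \to \ul{E}$ is a cohomology equivalence. The universal property follows by going up the Postnikov tower of the target.
\end{proof}

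\section{Applying the group completion theorem}
\label{completion}

Let $M$ be a non-empty compact manifold. Its class singles out a component $\Omega^\infty_{[M]} \bK\cM$. Translation identifies this component with $\Omega^\infty_0 \bK\cM$.

\begin{proposition}
\label{stab}
The canonical map $B\Diff(M) \to \Omega^\infty_{[M]} \bK\cM$ is a cohomology equivalence.
\end{proposition}

\begin{proof}
It is enough to show that the map is a homology isomorphism on each stalk. Fix $s \in S$, and let $G = \Diff(M)_s$ be the automorphism group of $M$ in the groupoid $\cM_s$.

By a frame we mean a germ at $(s,0)$ of a family of local diffeomorphisms from $V$ to $M$. Its centre is its value at $(s,0)$. Let $W_k$ be the set of $(k+1)$-tuples of frames with pairwise distinct centres. The semi-simplicial set $W_\bullet$ is contractible. Indeed, $M$ is infinite, so every finite subcomplex can be coned off by a frame with a new centre.

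The group $G$ acts transitively on $W_k$. To see this, restrict two given tuples to a small ball around $0$ and to a small neighbourhood of $s$. Each tuple then parametrizes $k+1$ disjoint subsets of $M$ which do not depend on the parameter and do not cover $M$. The two complements are diffeomorphic by Theorem \ref{serre}. So the identification of the two tuples extends to an element of $G$.

The stabilizer $G'$ of a tuple with centres $x_0, \dotsc, x_k$ consists of the elements which are the identity near all the points $(s,x_i)$. Thus $G' = \bigcup_j \Aut_{\cM_s}(M_j)$, where $M_1 \subsetneq M_2 \subsetneq \dotsb$ are compact open sets exhausting $M \setminus \{x_0, \dotsc, x_k\}$. By Theorem \ref{serre}, every compact manifold is a summand of each $M_{j+1} \setminus M_j$. So in homology, the colimit over $j$ inverts all of $\pi_0(\cM_s)$. By Theorem \ref{gc}, the map $BG' \to \Omega^\infty_{[M]} \bK\cM_s$ is a homology isomorphism.

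We have shown that the map from the semi-simplicial space $(W_\bullet)_{hG}$ to the constant semi-simplicial space $\Omega^\infty_{[M]} \bK\cM_s$ is a homology isomorphism in each degree. Its realization is the map in question.
\end{proof}

\section{Linearization}
\label{lin}

We now compare $\bK\cA$ with $\bK\cM$. To this end, we resolve both by sheaves for which we can write down generators.

\subsection{Resolutions}

Let $U$ be $D$ or $V$. The objects of the groupoid $\cM^U_k(S)$ are the tuples $(Z,u_0, \dotsc, u_k)$, where $Z$ is a compact manifold and the $u_i$ are $S$-families of local diffeomorphisms $Z \to U$. Morphisms are families of diffeomorphisms which commute with all the $u_i$. Omitting and repeating the $u_i$ makes $\cM^U_\bullet(S)$ a simplicial symmetric monoidal groupoid. We define $\cA^U_\bullet(S)$ in the same way, using affine manifolds and locally affine maps.

For $s \in S$, let $\Xi_{k,s}$ be the set of germs, at the points $(s,x)$ with $x \in U$, of $k$-tuples of families of local diffeomorphisms into $U$. We give it the usual topology of a space of germs, so that $\Xi_{k,s} \to U$ is a local homeomorphism. It is Hausdorff by the identity theorem for power series. The affine germs form an open subspace $\Xi^\aff_{k,s}$.

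\begin{lemma}
\label{res}
\begin{enumerate}
\item[(a)] Forgetting the $u_i$ gives equivalences $|\bK\cM^U_\bullet| \simeq \bK\cM$ and $|\bK\cA^U_\bullet| \simeq \bK\cA$.
\item[(b)] The homology of the stalk $\bK\cM^U_{k,s}$ is $C_c(\Xi_{k,s},\Zz)$, concentrated in degree $0$. The same holds for $\bK\cA^U_{k,s}$ and $\Xi^\aff_{k,s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $\cM$; the proof for $\cA$ is identical.

(a) The fibre of $B\cM^U_k(S) \to B\cM(S)$ over $Z$ is $I^{k+1}$, where $I$ is the set of $S$-families of local diffeomorphisms $Z \to U$. This set is non-empty, as $Z$ is a disjoint union of small chart domains. So $|I^{\bullet+1}|$ is contractible, and $|B\cM^U_\bullet(S)| \simeq B\cM(S)$. Now group complete and sheafify.

(b) Write $\Xi = \Xi_{k,s}$, and let $\cF$ be the groupoid of compact Hausdorff spaces equipped with a local homeomorphism to $\Xi$. An object $(Z,u_0, \dotsc, u_k)$ of $\cM^U_{k,s}$ defines an object of $\cF$: we send $z \in Z$ to the germ of $(u_1u_0^{-1}, \dotsc, u_ku_0^{-1})$, where $u_0$ is inverted near $(s,z)$. A morphism is sent to its value at $s$.

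This functor is an equivalence. Given $Z \to \Xi$, we take for $u_0$ the projection to $U$ and pull back the analytic structure along it. The other $u_i$ are obtained by representing the germs on the pieces of a finite clopen partition of $Z$. Given a homeomorphism $\varphi \colon Z \to Z'$ over $\Xi$, a morphism inducing it must equal $(u_0')^{-1} u_0$ near $(s,z)$, with $u'_0$ inverted near $(s,\varphi(z))$. By compactness, these local formulas define a family over a neighbourhood of $s$. Its inverse is obtained from $\varphi^{-1}$.

Since $\Xi$ is Hausdorff, every object of $\cF$ has the form $\coprod_j N_j \times O_j$, with finite sets $N_j$ and finitely many disjoint compact open sets $O_j \subseteq \Xi$. Every morphism is given by bijections of the $N_j$ after a refinement of the $O_j$. So $\cF$ is a filtered colimit of finite products of copies of the groupoid of finite sets. By Theorem \ref{gc}, $\bK\cF$ is the corresponding colimit of the spectra $\bigvee_j \Sz$. Its homology is $C_c(\Xi,\Zz)$.
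\end{proof}

\subsection{Explicit generators}

For the rest of this section, $U = D$. Put $\mathsf{C}_k = \pi_0 \bK\cM^D_k$ and $\mathsf{C}^\aff_k = \pi_0 \bK\cA^D_k$. By Lemma \ref{res}, these are the only homology sheaves, and $\mathsf{C}^\aff_k \subseteq \mathsf{C}_k$.

Choose a set $\Delta \subset D$ of representatives for $D/\pi D$. Then $\Delta_m = \Delta + \pi\Delta + \dots + \pi^{m-1}\Delta$ represents $D/\pi^m D$. Let $\mathcal{H}$ be the compact space of maps $h \colon D \to D$ of the form
\[
  h(y) = y + \sum_{|\alpha| \geq 2} a_\alpha y^\alpha \quad \text{with} \quad \nu(h) := \sup_\alpha q^{|\alpha|-1} |a_\alpha| \leq 1.
\]
For $h \in \mathcal{H}$ and $a \in D$, the derivative $h'(a)$ is congruent to $1$ modulo $\pi$. Define $h^a$ by
\[
  h(a + \pi y) = h(a) + \pi h'(a) h^a(y).
\]
The Taylor coefficients of $h$ at $a$ of degree $j \geq 2$ have norm at most $\nu(h) q^{1-j}$. In $h^a$ they are multiplied by $\pi^{j-1} h'(a)^{-1}$. Therefore
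\begin{equation}
\label{contract}
  h^a \in \mathcal{H} \quad \text{and} \quad \nu(h^a) \leq q^{-1} \nu(h).
\end{equation}

Fix $k$. For $m \geq 1$, let $Y_m \in \cP$ be the space of tuples $u = (u_0, \dotsc, u_k)$ of maps $D \to D$ of the form
\[
  u_0(y) = b + \pi^m y, \qquad u_i(y) = c_i + \pi^m g_i h_i(y) \quad (1 \leq i \leq k),
\]
where $b \in \Delta_m$, $c_i \in D$, $h_i \in \mathcal{H}$, and $g_i \in \GL_n(F)$ satisfies $\|g_i^{\pm 1}\| \leq q^{m-1}$. Let $Y^\aff_m$ be the closed subspace where all the $h_i$ are the identity. The tautological family over $Y_m$ defines a map from the free abelian sheaf $\Zz[Y_m]$ to $\mathsf{C}_k$.

\begin{lemma}
\label{gen}
These maps are injective, and $\mathsf{C}_k$ is the increasing union of the $\Zz[Y_m]$. Likewise, $\mathsf{C}^\aff_k$ is the increasing union of the $\Zz[Y^\aff_m]$.
\end{lemma}

\begin{proof}
The class of $u$ is the sum over $a \in \Delta$ of the classes of the tuples $u(a + \pi\,\cdot)$. These lie in $Y_{m+1}$, because
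\begin{equation}
\label{subdiv}
  u_i(a + \pi y) = u_i(a) + \pi^{m+1} g_i h_i'(a) h_i^a(y).
\end{equation}
So the images increase with $m$.

The rest is checked on stalks. An element of $(Y_m)_s$ is sent to the characteristic function of a section of $\Xi_{k,s}$ over $b + \pi^m D$. By the identity theorem, different elements give disjoint sections. This proves injectivity.

Now let $f$ be a family of local diffeomorphisms into $D$, defined near $(s,x)$, and choose $b \in \Delta_m$ with $x \in b + \pi^m D$. Write $f(b + \pi^m y) = f(b) + \pi^m f'(b) h(y)$. For parameters near $s$, the coefficients of $h$ of degree $j \geq 2$ are bounded by $C^j q^{-m(j-1)}$, and $\|f'(b)^{\pm 1}\| \leq C$, with $C$ independent of $m$. So for all large $m$, any given point of $\Xi_{k,s}$ lies in one of our sections of level $m$. These sections form a neighbourhood basis of the point. Hence every compact open subset of $\Xi_{k,s}$ is a finite union of them. After subdivision, it is a disjoint union of sections of the same level. This proves surjectivity. The affine case is the same.
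\end{proof}

\subsection{The shift}

Define $\theta \colon D \to D$ by $\theta(a + \pi x) = x$ for $a \in \Delta$ and $x \in D$. This is a locally affine local diffeomorphism, and
\begin{equation}
\label{theta}
  \theta(x + \pi z) = \theta(x) + z \quad \text{for all } x, z \in D.
\end{equation}
The formula
\[
  \tau(Z,u_0, \dotsc, u_k) = (Z,\theta u_0, \dotsc, \theta u_k)
\]
defines compatible simplicial endomorphisms of $\cM^D_\bullet$ and $\cA^D_\bullet$. So $\tau$ acts on the cofibre $Q_k$ of $\bK\cA^D_k \to \bK\cM^D_k$.

\begin{lemma}
\label{inv}
For all $k$ and $A$, the map $1 - \tau^*$ is bijective on $H^*(Q_k;A)$.
\end{lemma}

\begin{proof}
For $u \in Y_m$ and $a \in \Delta$, put $\tau_a(u) = \theta u(a + \pi\,\cdot)$. By \eqref{subdiv} and \eqref{theta},
\begin{align*}
  \theta u_0(a + \pi y) &= \theta(b + \pi^m a) + \pi^m y, \\
  \theta u_i(a + \pi y) &= \theta(u_i(a)) + \pi^m g_i h_i'(a) h_i^a(y).
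\end{align*}
We have $\theta(b + \pi^m a) \in \Delta_m$ and $h'_i(a) \in \GL_n(\cO)$. Hence $\tau_a$ is a continuous map from $Y_m$ to itself, and it preserves $Y^\aff_m$. Thus $\tau$ preserves the subsheaves $\Zz[Y_m]$ and $\Zz[Y^\aff_m]$ of $\mathsf{C}_k$, and it acts on them by $\sum_{a \in \Delta} \tau_a$.

The cohomology of $\Zz[Y_m]/\Zz[Y^\aff_m]$, that is, its $\Ext$ with values in $\ul{A}$, is the group
\[
  N_m = \{ \phi \in C(Y_m,A) : \phi = 0 \text{ on } Y^\aff_m \}
\]
in degree $0$. By Lemmas \ref{res} and \ref{gen}, $H^*(Q_k;A)$ therefore consists of $\varprojlim N_m$ in degree $0$ and $\varprojlim^1 N_m$ in degree $1$. So it is enough to prove that $1 - \tau^*$ is bijective on each $N_m$.

Let $\phi \in N_m$. The closed sets $\{u \in Y_m : \nu(h_i) \leq q^{-j} \text{ for all } i\}$ decrease to $Y^\aff_m$ as $j \to \infty$. By compactness, $\phi$ vanishes on one of them. By \eqref{contract}, any composite of $j$ of the maps $\tau_a$ takes values in the $j$-th set. Hence $(\tau^*)^j \phi = 0$ for large $j$, and $\sum_{j \geq 0} (\tau^*)^j$ is an inverse of $1 - \tau^*$.
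\end{proof}

\begin{theorem}
\label{linear}
The map $\bK\cA \to \bK\cM$ is a cohomology equivalence.
\end{theorem}

\begin{proof}
Let $Q$ be the cofibre. By Lemma \ref{res}, the forgetful map $|Q_\bullet| \to Q$ is an equivalence. This map does not change when we compose it with $\tau$. So $1 - \tau^* = 0$ on $H^*(|Q_\bullet|;A)$. On the other hand, by Lemma \ref{inv}, $1 - \tau^*$ is bijective on the first page of the first quadrant spectral sequence $H^j(Q_k;A) \Rightarrow H^{j+k}(|Q_\bullet|;A)$. So it is bijective on the abutment. It follows that $H^*(Q;A) = 0$.
\end{proof}

\section{The Thom spectrum}
\label{thom}

\subsection{The Thom isomorphism}

Put $\Sz_c(V) = \bK\cA^V_0$. By Lemma \ref{res}, its homology is the constant sheaf with value $C_c(V,\Zz)$, in degree $0$. The sheaf of groups $\Aff$ acts on it by composition with $u_0$. Hence $\GL_n(F)$ acts on
\[
  J := \Sz_c(V)_{hV}.
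\]

\begin{lemma}
\label{orbits}
We have $\bK\cA \simeq \Sz_c(V)_{h\Aff} \simeq J_{h\GL_n(F)}$.
\end{lemma}

\begin{proof}
For $\gamma_1, \dotsc, \gamma_k \in \Aff(S)$, send $(Z,u)$ to $(Z, u, \gamma_1 u, \dotsc, \gamma_k \cdots \gamma_1 u)$. This defines a simplicial map from the bar construction $(\Aff^\bullet)_+ \wedge \Sz_c(V)$ to $\bK\cA^V_\bullet$. For $U = V$ we have $\Xi^\aff_{k,s} = V \times \Aff_s^k$, where $\Aff_s$ is discrete. By Lemma \ref{res}(b), our map is therefore a homology isomorphism on stalks in each degree, hence an equivalence. Now apply Lemma \ref{res}(a).
\end{proof}

The proof of the next proposition shows that $J$ has the cohomology of a sphere at each prime, except that it has none at $p$ in characteristic $p$. In this sense $J_{h\GL_n(F)}$ is a Thom spectrum. To describe its orientation characters, put $\omega(g) = |\det g| \in \Zz[\frac{1}{p}]^\times$. If $F$ has characteristic $0$, put also
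\[
  d = n[F:\Qz_p], \qquad \omega_p(g) = N_{F/\Qz_p}(\det g) \, |\det g| \in \Zz_p^\times.
\]

\begin{proposition}
\label{thomiso}
\begin{enumerate}
\item[(a)] If $A$ is a $\Zz[\frac{1}{p}]$-module, then
\[
  H^i(\bK\cA;A) \cong \Hc^i(\GL_n(F);A(\omega^{-1})).
\]
\item[(b)] If $A$ is killed by a power of $p$ and $F$ has characteristic $0$, then
\[
  H^i(\bK\cA;A) \cong \Hc^{i-d}(\GL_n(F);A(\omega_p^{-1})).
\]
\item[(c)] If $A$ is killed by a power of $p$ and $F$ has characteristic $p$, then $H^*(\bK\cA;A) = 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The module $C_c(V,\Zz)$ is the union of the modules $\Zz[V/L]$ of $L$-invariant functions, where $L$ runs through a sequence of lattices shrinking to $0$. So $H^*(J;A)$ is computed, through the Milnor sequence, by the tower of the groups $\Hc^*(L;A)$ with the corestriction maps.

In case (a), these groups vanish in positive degrees, and in degree $0$ the maps are bijective. Hence $H^*(J;A)$ is the group of translation invariant functionals $C_c(V,\Zz) \to A$, in degree $0$. These are the multiples of the Haar integral. So we get $A(\omega^{-1})$.

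In case (b), we have $\Hc^t(L;A) = \Hom(\Lambda^t L,A)$, with exterior powers over $\Zz_p$. For $L' \subseteq L$, corestriction is dual to the transfer $\Lambda^t L \to \Lambda^t L'$. Inside $\Lambda^t V$, the transfer is multiplication by $[L:L']$. For $L' = pL$, this is $p^{d-t}$ times an isomorphism. So the tower is pro-zero for $t < d$ and constant for $t = d$. The maps $x \mapsto \vol(L)\, x$ identify all the $\Lambda^d L$, compatibly with the transfers, with one and the same lattice in $\Lambda^d V$. An element $g$ sends $x \in \Lambda^d L$ to $N_{F/\Qz_p}(\det g)\, x \in \Lambda^d (gL)$, so it acts on this lattice by $\omega_p(g)$. Hence $H^*(J;A)$ is $A(\omega_p^{-1})$, in degree $d$.

In case (c), $L'$ is a direct factor of the group $L$, so restriction from $L$ to $L'$ is surjective. Restriction followed by corestriction is multiplication by $[L:L']$. So corestriction vanishes as soon as $[L:L']$ kills $A$, and $H^*(J;A) = 0$.

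These computations are natural in $A$, and they apply to $C(S,A)$ as well. By \eqref{internal}, they determine the sheaf of maps from $J$ to $\ul{HA}$: it has at most one homotopy sheaf, the constant one just described. Taking homotopy fixed points under $\GL_n(F)$, we obtain the proposition from Lemma \ref{orbits} and \eqref{cont}.
\end{proof}

Central elements act trivially on group cohomology. Applied to the scalar matrices $\pi$ and $1+p$, this shows:
\begin{equation}
\label{kill}
  H^*(\bK\cA;A) \text{ is killed by }
  \begin{cases}
    q^n - 1 & \text{in case (a)}, \\
    (1+p)^d - 1 & \text{in case (b)}.
  \end{cases}
\end{equation}

\subsection{Lattices}

Consider the ordered simplicial complex whose $k$-simplices are the chains of $\cO$-lattices
\[
  \sigma \colon \quad L_0 \supsetneq L_1 \supsetneq \dots \supsetneq L_k \supseteq \pi L_0
\]
in $V$. Put $n_i = \dim L_{i-1}/L_i \geq 1$ for $1 \leq i \leq k$, and $n_0 = \dim L_k/\pi L_0 \geq 0$. Then $n_0 + \dots + n_k = n$, so $k \leq n$. We call $(n_0, \dotsc, n_k)$ the type of $\sigma$.

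Let $T_k$ be the set of pairs $(\sigma,Z)$, where $\sigma$ is a $k$-simplex and $Z$ is a coset of $L_0$. The group $\Aff$ acts on $T_k$ with one orbit for each type. The stabilizers are compact and open, and they are extensions of $\prod_i \GL_{n_i}(\Fz_q)$ by pro-$p$ groups.

The groupoids $\Sym T_k$ form a semi-simplicial object. The face $d_i$ omits $L_i$, and $d_0$ in addition replaces $Z$ by the family of its $L_1$-cosets. Let $\cB_k$ be the sheaf of action groupoids of $\Aff$ on $T_k$. The same formulas make $\Sym \cB_\bullet$ a semi-simplicial object.

\begin{lemma}
\label{building}
We have $\bK\cA \simeq |\bK \Sym \cB_\bullet|$, where $\bK \Sym \cB_k \simeq \Sigma^\infty_+ B\cB_k$.
\end{lemma}

\begin{proof}
Send a family of pairs $(\sigma,Z)$ to the disjoint union of the cosets $Z$, with its tautological map to $V$. This gives an $\Aff$-equivariant map $|\bK \Sym T_\bullet| \to \Sz_c(V)$. By Theorem \ref{gc}, $(\bK \Sym T_k)_{h\Aff} \simeq \bK \Sym \cB_k$. So by Lemma \ref{orbits}, it suffices to show that our map is a homology isomorphism.

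For a direct system $\Phi$ of abelian groups, indexed by the lattices under reverse inclusion, consider the augmented complex
\[
  \dots \to \bigoplus_{\dim \sigma = 1} \Phi(L_0) \to \bigoplus_{\dim \sigma = 0} \Phi(L_0) \to \varinjlim \Phi \to 0.
\]
We need its exactness for $\Phi(L) = \Zz[V/L]$, and we prove it for all $\Phi$. The complex is an exact functor of $\Phi$ which commutes with direct sums. So it is enough to treat the projective generators. For a lattice $L$, the corresponding generator has value $\Zz$ on the sublattices of $L$ and $0$ elsewhere. In this case we obtain the augmented chain complex of the subcomplex spanned by the sublattices of $L$.

This subcomplex is contractible. Indeed, $\varphi_j(L') = L' + \pi^j L$ defines a simplicial self-map for every $j \geq 0$. Since $\varphi_{j+1}(L_k) \supseteq \pi \varphi_j(L_0)$, the chains
\[
  \varphi_j(L_0) \supseteq \dots \supseteq \varphi_j(L_i) \supseteq \varphi_{j+1}(L_i) \supseteq \dots \supseteq \varphi_{j+1}(L_k)
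\]
span simplices. They provide a homotopy between $\varphi_j$ and $\varphi_{j+1}$. The map $\varphi_0$ is constant, and on any finite subcomplex $\varphi_j$ is the identity for large $j$.
\end{proof}

\begin{corollary}
\label{small}
The sheaf $\bK\cA$ is small.
\end{corollary}

\begin{proof}
By Lemma \ref{building}, $\bK\cA$ is built in finitely many steps from the classifying sheaves of compact open subgroups of $\Aff$. Hence $H^i(\bK\cA;-)$ commutes with filtered colimits. Moreover, $H^i(\bK\cA;\Fz_\ell)$ is finite for every prime $\ell$. For $\ell \neq p$, this holds because these subgroups are virtually pro-$p$. For $\ell = p$, it follows from Lazard's theorem in characteristic $0$, and from Proposition \ref{thomiso}(c) in characteristic $p$.

By \eqref{kill}, the rational cohomology vanishes. So $H^{i+1}(\bK\cA;\Zz) = H^i(\bK\cA;\Qz/\Zz)$, and this group has finite exponent, again by \eqref{kill}. Its elements of order dividing $\ell$ come from $H^i(\bK\cA;\Fz_\ell)$. Thus it is finite.
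\end{proof}

\begin{definition}
\label{defMT}
We denote by $\MT_n(F)$ the spectrum which Lemma \ref{const} attaches to the Thom spectrum $J_{h\GL_n(F)} \simeq \bK\cA$.
\end{definition}

Its homotopy groups are finite, and its cohomology is given by Proposition \ref{thomiso}.

\subsection{Reduction to the residue field}

Consider cyclic diagrams of $\Fz_q$-vector spaces
\[
  W \colon \quad W_k \to \dots \to W_1 \to W_0 \to W_k.
\]
Call such a diagram elementary if all spaces are $\Fz_q$, one arrow is zero, and the other arrows are identities. Let $\cW_k$ be the following groupoid. An object is a diagram $W$ together with a torsor under $\coker(W_k \to W_0)$. We require that $W$ is isomorphic to a direct sum of $n$ elementary diagrams, and that $n_i := \dim \coker(W_i \to W_{i-1})$ is positive for $1 \leq i \leq k$. We put $n_0 = \dim \coker(W_0 \to W_k)$. (For $k = 0$, the map $W_k \to W_0$ is the identity, while $W_0 \to W_k$ is the only arrow of the diagram.)

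The isomorphism classes in $\cW_k$ correspond to the types $(n_0, \dotsc, n_k)$. The $k+1$ elementary diagrams are pairwise non-isomorphic, and each has endomorphism ring $\Fz_q$. So the action on the cokernels of the arrows exhibits the automorphism group of an object as an extension of $\prod_i \GL_{n_i}(\Fz_q)$ by a finite $p$-group.

We make $\Sym \cW_\bullet$ a semi-simplicial object. The face $d_i$ omits $W_i$ and composes the adjacent arrows. In addition, $d_k$ pushes the torsor forward to $\coker(W_{k-1} \to W_0)$, and $d_0$ replaces the torsor by the family of its orbits under $\coker(W_k \to W_1)$. The spectrum
\[
  E_{n,q} := |\bK \Sym \cW_\bullet|
\]
is defined without reference to $F$.

\begin{proposition}
\label{residue}
We have $\MT_n(F)[\frac{1}{p}] \simeq E_{n,q}[\frac{1}{p}]$.
\end{proposition}

\begin{proof}
To $(\sigma,Z) \in T_k$ attach the spaces $W_i = L_i/\pi L_i$ and the torsor $Z/L_k$ under $L_0/L_k$. The arrows $W_i \to W_{i-1}$ are induced by the inclusions, and $W_0 \to W_k$ is induced by multiplication with $\pi$. A basis adapted to $\sigma$ splits $W$ into elementary diagrams. The construction is functorial for affine maps, depends on them in a locally constant way, and is compatible with the faces. So Lemma \ref{building} gives a map $\bK\cA \to \ul{E_{n,q}}$.

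The functor $\cB_k \to \cW_k$ is bijective on isomorphism classes. On automorphism groups, it is a map between two extensions of $\prod_i \GL_{n_i}(\Fz_q)$ by pro-$p$ groups which induces the identity on the quotient. So our map is an isomorphism on cohomology with coefficients in any $\Zz[\frac{1}{p}]$-module. By Lemma \ref{const}, it factors through a map of connective spectra $\MT_n(F) \to E_{n,q}$ with the same property.
\end{proof}

\section{Final result}
\label{final}

\begin{theorem}
\label{main}
Let $F$ be a non-archimedean local field with residue field $\Fz_q$ of characteristic $p$, and let $M$ be a non-empty compact $F$-analytic manifold of dimension $n \geq 1$. For every discrete abelian group $A$, there is an isomorphism
\[
  \Hc^*(\Diff(M);A) \cong H^*(\Omega^\infty_0 \MT_n(F);A),
\]
natural in $A$ and compatible with cup products. The homotopy groups of $\MT_n(F)$ are finite, $\pi_0 \MT_n(F) = \Zz/(q-1)$, and $\MT_n(F)[\frac{1}{p}]$ depends only on $n$ and $q$.
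\end{theorem}

\begin{proof}
By Theorem \ref{linear} and Corollary \ref{small}, $\bK\cM$ is small. So Lemma \ref{const} provides a cohomology equivalence $\bK\cM \to \ul{E}$. Its composite with $\bK\cA \to \bK\cM$ is again a cohomology equivalence, whence $E \simeq \MT_n(F)$.

For connective $X$ we have $H^0(X;A) = \Hom(\pi_0 X,\ul{A})$. Since $\pi_0 \bK\cM$ is constant, the map $\bK\cM \to \ul{E}$ is therefore an isomorphism on $\pi_0$. Consequently, it induces a cohomology equivalence of the connected covers. By Proposition \ref{stab} and Lemma \ref{loop}, both maps in
\[
  B\Diff(M) \longrightarrow \Omega^\infty_0 \bK\cM \longrightarrow \ul{\Omega^\infty_0 \MT_n(F)}
\]
are cohomology equivalences. The isomorphism now follows from \eqref{cont}. The remaining assertions are contained in Lemma \ref{const} and Proposition \ref{residue}.
\end{proof}

In particular, $\Hc^i(\Diff(M);\Zz)$ is finite for every $i > 0$, and it does not depend on the Serre invariant of $M$. Let us see which primes occur. We call $\Diff(M)$ $\ell$-acyclic if $\Hc^i(\Diff(M);\Fz_\ell) = 0$ for all $i > 0$.

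\begin{corollary}
\label{primes}
Let $\ell \neq p$ be a prime.
\begin{enumerate}
\item[(a)] $\Diff(M)$ is $\ell$-acyclic if and only if $\ell$ does not divide $q^n - 1$.
\item[(b)] If $\ell$ divides $q^n - 1$ but not $q - 1$, then the least $i > 0$ with $\Hc^i(\Diff(M);\Fz_\ell) \neq 0$ is $2n-1$.
\item[(c)] If $F$ has characteristic $p$, then $\Diff(M)$ is $p$-acyclic.
\item[(d)] If $F$ has characteristic $0$, then $\Hc^i(\Diff(M);\Qz_p/\Zz_p)$ vanishes for $0 < i < n[F:\Qz_p]$. For $i = n[F:\Qz_p]$, it is isomorphic to the group of $p$-power roots of unity in $F$. If $[F(\mu_p):F]$ does not divide $n$, then $\Diff(M)$ is $p$-acyclic.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $E = \MT_n(F)$. It is the product of its localizations $E_{(\ell)}$ at all primes. If $\ell$ does not divide $q-1$, in particular if $\ell = p$, then $E_{(\ell)}$ is connected. In this case, by the Hurewicz theorem, $E_{(\ell)}$ and $\Omega^\infty E_{(\ell)}$ have the same first non-vanishing reduced homology group.

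So (c) follows from Proposition \ref{thomiso}(c), and the ``if'' part of (a) follows from \eqref{kill}. For (d), recall from local class field theory that $x \mapsto N_{F/\Qz_p}(x)|x|$ corresponds to the cyclotomic character or to its inverse, depending on the normalization (\cite{Ser2}, Chapter XIV, \S 7). Hence the invariants of $(\Zz/p^r)(\omega_p^{-1})$ form a cyclic group of order $\#\mu_{p^r}(F)$, and the centre of $\GL_n(F)$ acts trivially on $\Fz_p(\omega_p^{-1})$ only if $[F(\mu_p):F]$ divides $n$. Now apply Proposition \ref{thomiso}(b).

Suppose that $\ell$ divides $q - 1$. Then $H^1(E;\Fz_\ell) = \Hc^1(\GL_n(F);\Fz_\ell)$ contains the two-dimensional space of continuous homomorphisms $F^\times \to \Fz_\ell$. The group $\pi_0 E$ accounts only for the one-dimensional space $\Ext(\Zz/(q-1),\Fz_\ell)$. So $\pi_1 E \otimes \Fz_\ell \neq 0$, and $\Diff(M)$ is not $\ell$-acyclic.

It remains to prove (b). Here $\ell$ is odd, the order $e$ of $q$ modulo $\ell$ is greater than $1$, and $n = re$ for some $r \geq 1$. Let $R$ be the algebra in Theorem \ref{quillen}. We give $H_*(\GL_m(\Fz_q))$ the weight $m$ and write $\bar{R}$ for the part of positive weight. By Proposition \ref{residue}, there is a spectral sequence
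\[
  E^1_{k,*} = H_*(B\cW_k;\Fz_\ell) \Longrightarrow H_{k+*}(E;\Fz_\ell).
\]
The term $E^1_{k,*}$ is the part of weight $n$ in $R \otimes \bar{R}^{\otimes k}$. The face $d_i$ acts by block sum on the factors $i$ and $i+1$, counted modulo $k+1$. The face $d_0$ involves in addition the transfer to the stabilizer of one of the $q^{n_1}$ orbits in the torsor. This stabilizer has the same $\Fz_\ell$-homology as the whole automorphism group, so the transfer is multiplication by $q^{n_1}$. Thus $E^1$ is the part of weight $n$ of the normalized Hochschild complex of $R$, with coefficients in $R$ twisted on one side by the automorphism which is $q^m$ in weight $m$.

This automorphism multiplies $\varepsilon$ by $q$ and fixes all the $\xi_j$ and $\eta_j$. The twisted Hochschild homology of $\Fz_\ell[\varepsilon]$ is given by the kernel and the cokernel of multiplication by $(q-1)\varepsilon$. So it is $\Fz_\ell$, in weight and degree $0$. By the K\"unneth formula, $E^2$ is the part of weight $n$ in
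\[
  \bigotimes_{j \geq 1} \Fz_\ell[\xi_j] \otimes \Lambda[\xi'_j] \otimes \Lambda[\eta_j] \otimes \Gamma[\eta'_j].
\]
Here $\Gamma$ denotes a divided power algebra, and $\xi'_j$, $\eta'_j$ are the suspensions of $\xi_j$, $\eta_j$, in the column $k = 1$. All these generators have weight $e$. All have total degree at least $2e$, except for $\eta_1$, which has degree $2e-1$ and square zero. Hence $E^2$ vanishes in total degrees below $2n-1$ and in the columns $k > r$. The product of $\eta_1$ with the $(r-1)$-th divided power of $\eta'_1$ has total degree $2n-1$ and lies in the column $r-1$. It can neither support nor receive a further differential. So the homology of $E$ modulo $\ell$ starts in degree $2n-1$.
\end{proof}

For curves, the spectrum can be written down in classical terms. Put $\mu = \Fz_q^\times$, and let $t \colon \Sigma^\infty_+ B\mu \to \Sz$ be the transfer to the trivial subgroup. Let $N$ be the composite of $t$ with the inclusion $\Sz \to \Sigma^\infty_+ B\mu$ of the base point.

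\begin{corollary}
\label{curves}
We have
\[
  \MT_1(F)[\tfrac{1}{p}] \simeq \cofib(N) \simeq \Sigma^\infty B\mu \vee \cofib(t).
\]
If $F$ contains no root of unity of order $p$, then $\MT_1(F) \simeq \MT_1(F)[\frac{1}{p}]$. In particular, $\Diff(\Fz_2[[T]])$ has no continuous cohomology in positive degrees.
\end{corollary}

\begin{proof}
For $n = 1$, we have $B\cW_0 = B\mu$ and $B\cW_1 = B(\Fz_q \rtimes \mu)$, and $E_{1,q}$ is the cofibre of $d_0 - d_1$. After inverting $p$, we may restrict both faces to $B\mu \subseteq B\cW_1$. There $d_1$ is the identity. The torsor $\Fz_q$ is the union of a fixed point and a free $\mu$-orbit, so $d_0 = 1 + N$. The splitting of $\cofib(N)$ comes from $\Sigma^\infty_+ B\mu \simeq \Sz \vee \Sigma^\infty B\mu$. The homology of $\cofib(N)$ is $\Zz/(q-1)$ in every degree $\geq 0$, so $p$ is already invertible on it. The second assertion follows from Corollary \ref{primes}(c) and (d). For $q = 2$, the map $N$ is an equivalence.
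\end{proof}

We can now return to the situation of \cite{CuLi2}. Let $F = \Fz_q((T))$ and $K = \Fz_q(T)$. We have $K^\times = \mu \times \langle T \rangle \times \Gamma'$, where $\Gamma'$ is the free abelian group on the irreducible polynomials with constant term $1$. Let $G_K$ be the discrete group of those diffeomorphisms of $\Fz_q[[T]]$ which are locally given by elements of $K \rtimes K^\times$. It is the topological full group of the groupoid underlying $C_0(F) \rtimes K \rtimes K^\times$, restricted to $\Fz_q[[T]]$.

\begin{proposition}
\label{ring}
We have $H_*(G_K;\Zz) \cong H_*(\Omega^\infty_0(\MT_1(F) \wedge B\Gamma'_+);\Zz)$.
\end{proposition}

\begin{proof}
The groupoid is purely infinite and minimal, since $K \rtimes K^\times$ can move any compact set into any ball. The category $\cC$ in Theorem \ref{li} is equivalent to the groupoid of compact curves with an atlas whose transition maps are locally in $K \rtimes K^\times$. The proofs of Lemmas \ref{res}, \ref{orbits} and \ref{building} apply to $\cC$, without parameters and with the discrete group $K \rtimes K^\times$ in place of $\Aff$. So does the proof of Proposition \ref{thomiso}(c), with $K \cap L$ in place of $L$. Hence $p$ is invertible on $\bK\cC$.

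The group $K \rtimes K^\times$ is dense in $\Aff$, so it acts transitively on $T_0$ and on $T_1$. In both cases the stabilizer is $(K \cap \cO) \rtimes (\mu \times \Gamma')$. Away from $p$, this group has the homology of its retract $\mu \times \Gamma'$. Since $\Gamma'$ acts trivially on $\cO/T\cO$, the two faces become the self-maps $1$ and $(1+N) \wedge 1$ of $\Sigma^\infty_+ B\mu \wedge B\Gamma'_+$. Thus $\bK\cC \simeq \cofib(N) \wedge B\Gamma'_+$, and Corollary \ref{curves} finishes the proof.
\end{proof}

On the representation ring of $\mu$, transfer to the trivial subgroup and back is given by the $(q-1) \times (q-1)$ matrix all of whose entries are $1$. Its kernel and cokernel are the groups $\Zz^{q-2}$ found in Section 5 of \cite{CuLi2}, and the torus $B\Gamma'$ supplies the remaining exterior algebra in the main theorem of that paper. Theorem \ref{main} also gives a precise local form to the analogy between number fields and function fields observed there. Away from $p$, the groups $\Diff(\Zz_p^n)$ and $\Diff(\Fz_p[[T]]^n)$ have isomorphic continuous cohomology rings for every $n$.

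\end{document}
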